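\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\ep{\varepsilon}
\def\om{\omega}
\def\Om{\Omega}
\def\R{\mathbb{R}}
\def\d{\,{\rm d}}
\def\cD{\mathcal{D}}
\def\cN{\mathcal{N}}
\def\cT{\mathcal{T}}
\def\cI{\mathcal{I}}
\def\tU{\widetilde U}
\newcommand{\jp}[1]{\langle #1\rangle}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator\curl{curl}
\DeclareMathOperator\dive{div}
\DeclareMathOperator\supp{supp}
\DeclareMathOperator\sgn{sgn}

\begin{document}
\title[Vortex sheets and no-slip boundaries]{The vanishing viscosity limit for vortex sheets in domains with no-slip boundary}
\author{Claude}
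\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the 2D Navier--Stokes equations with the no-slip condition in a bounded or exterior domain with analytic boundary and any finite number of holes. The initial velocity has locally finite energy, and its vorticity is a compactly supported measure whose positive and negative parts have disjoint supports. No regularity or symmetry of this measure is assumed. Our main result is that, on a time interval independent of the viscosity, every vanishing viscosity limit is a weak solution of the Euler equations. This solution is boundary-coupled and conserves the circulation around each boundary component, and the viscous forces on the obstacles converge to the inviscid ones. The proof combines a finite propagation estimate for vorticity, which involves only its mass and is uniform in the viscosity, with a boundary layer estimate which makes no reference to an Euler solution. The first of these estimates also yields two further results, both local in time. The theorems of Delort and Majda extend to sheets of both signs with disjoint supports, and Kelvin's theorem holds on the boundary of any smooth domain for the solutions obtained by mollifying such data.
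\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Vortex sheets are the simplest model of the thin shear layers seen at high Reynolds number: the velocity jumps across a curve and the vorticity is a measure. Real fluids are viscous and adhere to walls. If weak solutions of the Euler equations with measure vorticity are to describe such fluids, they should arise from the Navier--Stokes equations with the no-slip condition as the viscosity tends to zero. In this article we prove that they do, for a positive time, when the sheet starts away from an analytic wall.

Delort \cite{Delort} constructed global weak solutions for initial vorticities in $H^{-1}$ whose singular part has one sign, by mollifying the data. Majda \cite{Majda} obtained such solutions in the full plane by vanishing viscosity; see also \cite{EM,Schochet}. Lopes Filho, Nussenzveig Lopes and Xin \cite{LNX} treated sheets of both signs which are mirror images of each other. Very recently Li \cite{Li} used convex integration to construct weak solutions in the plane with no sign condition. That construction does not address the limits of viscous or smooth flows.

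The interaction of Delort's solutions with compact boundaries was analyzed by Iftimie, Lopes Filho, Nussenzveig Lopes and Sueur \cite{ILNS}, and their paper is the origin of the present one. They showed that the circulation around an obstacle makes sense at this level of regularity, and that for limits of mollified solutions it cannot fall below its initial value. They also showed that the force on an obstacle is well defined exactly when the solution is \emph{boundary-coupled}, that is, when test fields tangent to the boundary are allowed. They left open whether Delort's solutions conserve circulation and whether they are boundary-coupled. Behind these questions lies a more basic one, which they single out in their conclusion: do no-slip Navier--Stokes flows with fixed initial data converge to a weak solution of the Euler equations at all?

The known answers require either regularity or special structure. Kato's criterion \cite{Kato} presupposes a smooth Euler flow. Convergence for short time holds for analytic data \cite{SC}, for smooth vorticity supported away from the wall by a theorem of Maekawa \cite{Maekawa}, and for smooth data which are analytic near the wall \cite{KVW,BNNT}. The results closest to ours concern the half-plane. Huang, Wang, Yue and Zhang \cite{HWYZ} extended Maekawa's theorem to bounded vorticity, and Wang, Yue and Zhang \cite{WYZ} treated a single point vortex. In all these cases the limit is unique and known in advance. For vortex sheets there are results under circular symmetry \cite{LMNT}, and there is the conditional theorem of Constantin, Lopes Filho, Nussenzveig Lopes and Vicol \cite{CLNV}, which assumes that the viscous vorticities stay locally bounded in $L^1$ and do not concentrate.

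Our main result, Theorem \ref{main}, makes assumptions only on the domain and the initial data. The vorticity may be any difference of two nonnegative measures in $H^{-1}$ with disjoint compact supports, plus a compactly supported function in $L^p$, $p>2$. We show that for a positive time every vanishing viscosity limit is a boundary-coupled weak solution and conserves the circulations. To our knowledge this is the first such result for vortex sheets without symmetry. For sheets of both signs the conclusion appears to be new even in the absence of a boundary. The result is local in time, and we do not settle the global problem.

Two difficulties have to be overcome. First, the velocity of a sheet is unbounded, so nothing obvious prevents some vorticity from reaching the wall, or the sheet of the opposite sign, at once. The classical bounds on the support \cite{Marchioro,ISG} require a bounded velocity, and the bounds for unbounded velocity in \cite{HLN} control only the amount of distant vorticity. We use a hierarchy of moments, an idea which goes back to Gamblin's appendix to \cite{ISG}, and keep the convolution structure of this hierarchy. Our Lemma \ref{moments} belongs to this line of work, in which the large time bound was recently improved by Cao, Fan and Wang \cite{CFW}. We make no claim about large time confinement. What matters here is that the estimate is local, depends only on the mass, and survives viscosity with an exponentially small error.

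Second, the flow near the sheet is unstable and possibly not unique, so there is no approximate solution to expand around. We estimate the boundary layer using only the energy inequality and the smallness of the vorticity in a strip parallel to the wall. The use of such a strip is Maekawa's idea \cite{Maekawa}, see also \cite{KVW,HWYZ}. Our unknown is adapted from Ukai's formula for the Stokes system \cite{Ukai}, and its boundary value is controlled by means of Kato's corrector \cite{Kato}. We let the radius of analyticity decrease at a rate determined by the solution, a device due to Chemin \cite{Chemin} and applied to the Prandtl equations in \cite{ZZ}.

The article is organized as follows. Section 2 contains the notation and the known results that we use. In Section 3 we prove the propagation estimate. In Section 4 we apply it to the cases without a boundary layer, namely viscous flow in the plane and ideal flow with mollified data. In Section 5 we state the main theorem and reduce it to an estimate for the boundary layer, which is proved in Section 6. Section 7 deals with the forces on the boundary, and Section 8 with the scope of the results and the questions that remain.

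\section{Notation and preliminary estimates}

Throughout, $\Om$ is either $\R^2$ or a connected open set whose boundary consists of finitely many disjoint smooth Jordan curves $\Gamma_j$. In the second case it is a bounded domain or an exterior domain. Points of the plane are denoted by $z$, and $z^\perp=(-z_2,z_1)$, $K(z)=z^\perp/(2\pi|z|^2)$. We write $N_r(S)$ for the closed $r$-neighborhood of a set $S$, and $L^2_\sigma$ for the space of square integrable, divergence free fields on $\Om$ tangent to $\partial\Om$.

If $\Om$ is bounded we set $V=0$. Otherwise we allow circulation at infinity by fixing a smooth field $V(z)=\vartheta(|z|)z^\perp/|z|^2$. Here $\vartheta$ is constant for large $|z|$, and $V$ vanishes on an open disk centered at the origin which contains $\R^2\setminus\Om$. The field $V$ is a stationary Euler flow.

\begin{definition}
An initial velocity $u_0\in V+L^2_\sigma$ is \emph{separated} if
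\[
\curl u_0=\mu^+-\mu^-+g,
\]
where $\mu^\pm$ are nonnegative finite measures supported in disjoint compact sets $S_\pm\subset\Om$, and $g\in L^p(\Om)$ has compact support in $\Om$, for some $2<p<\infty$.
\end{definition}

Any of the three terms may vanish. We denote by $M>0$ an upper bound for the masses of $\mu^\pm$, and by $d\in(0,\infty]$ the smallest of the distances between $S_+$, $S_-$ and $\partial\Om$.

\begin{definition}
A weakly continuous map $u:[0,T]\to V+L^2_\sigma$ with $u(0)=u_0$ is a \emph{boundary-coupled weak solution} of the Euler equations if
\begin{equation}\label{weak}
\int_0^T\!\!\int_\Om\big(u\cdot\partial_t\phi+u\otimes u:\nabla\phi\big)+\int_\Om u_0\cdot\phi(0)=0
\end{equation}
for all divergence free $\phi\in C^\infty_c([0,T)\times\overline\Om)$ tangent to $\partial\Om$. We say that it \emph{remains separated} if there is a constant $C$ such that, for every $t\in[0,T]$,
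\[
\curl u(t)=\mu^+_t-\mu^-_t+g_t,\qquad \supp\mu_t^\pm\subset N_{C\sqrt t}(S_\pm),
\]
where the two neighborhoods are disjoint and contained in $\Om$, the measure $\mu^\pm_t\geq0$ has the same mass as $\mu^\pm$, and $\|g_t\|_{L^s}\leq\|g\|_{L^s}$ for $s=1,p$.
\end{definition}

The first notion is the one in \cite[Section 8]{ILNS}. A solution which remains separated is $W^{1,p}$ near $\partial\Om$, so its circulations around the $\Gamma_j$ are ordinary line integrals.

The Navier--Stokes system is
\begin{equation}\label{NS}
\begin{gathered}
\partial_tu^\nu+u^\nu\cdot\nabla u^\nu+\nabla\pi^\nu=\nu\Delta u^\nu,\qquad \dive u^\nu=0,\\
u^\nu|_{\partial\Om}=0,\qquad u^\nu(0)=u_0.
\end{gathered}
\end{equation}
We use the following classical facts, see \cite{Lady}; the terms containing $V$ are of lower order and do not affect the proofs. There is a unique global solution with $u^\nu-V\in C([0,T];L^2_\sigma)\cap L^2(0,T;H^1_0)$ for all $T$. For fixed $\nu$ it depends continuously on $u_0$ in this space. If $u_0-V\in H^2\cap H_0^1$, then $u^\nu-V\in C([0,T];H^2)$, $\partial_tu^\nu\in L^2(0,T;H^1)$, and $u^\nu$ is smooth for $t>0$. Finally, for $\nu\leq1$ and on bounded time intervals,
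\begin{equation}\label{energy}
\|u^\nu(t)-V\|_{L^2}^2+\nu\int_0^t\|\nabla u^\nu\|_{L^2}^2\leq C
\end{equation}
with $C$ independent of $\nu$. The same bound holds for smooth Euler flows.

By the continuous dependence, when studying the limit $\nu\to0$ we may replace $u_0$ by a nearby datum, chosen for each $\nu$ so close that the solution changes by at most $\nu$ in $C([0,1/\nu];L^2)\cap L^2(0,1/\nu;H^1)$. In particular we may mollify $\curl u_0$ with a nonnegative radial kernel of radius at most $\nu$. This amounts to mollifying $u_0$ away from $\partial\Om$ and leaving it unchanged near $\partial\Om$, where it is harmonic.

We will split the vorticity into solutions of the linear equation
\begin{equation}\label{linear}
\partial_tf+u\cdot\nabla f=\nu\Delta f\quad\text{in }\R^2,
\end{equation}
where $u$ is bounded and divergence free. Velocities on $\Om$ are extended by zero for this purpose. Equation \eqref{linear} preserves positivity and the integral, and does not increase any $L^s$ norm. For $\nu>0$, Nash's estimate gives
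\begin{equation}\label{nash}
\|f(t)\|_{L^{s'}}\leq C(\nu t)^{\frac1{s'}-\frac1s}\|f(0)\|_{L^s},\qquad 1\leq s\leq s'\leq\infty,
\end{equation}
with $C$ independent of $u$, see \cite{CL}. We also recall that
\begin{equation}\label{BS}
\|K*f\|_{L^\infty}\leq C\|f\|_{L^1}^{1/2}\|f\|_{L^\infty}^{1/2},\qquad \|K*f\|_{L^\infty}\leq C_p\|f\|_{L^1\cap L^p}.
\end{equation}

\begin{lemma}\label{remainder}
Let $u\in V+L^2_\sigma$ and $r\leq1$. Suppose that $\curl u=f+h$ in a disk $B(z,r)\subset\Om$, with $f\in L^1\cap L^\infty(\R^2)$ and $h\in L^1\cap L^p(\R^2)$. Then $|u-K*f|(z)\leq A/r$, where $A$ depends only on $V$, $p$ and upper bounds for $\|u-V\|_{L^2}$, $\|f\|_{L^1}$ and $\|h\|_{L^1\cap L^p}$.
\end{lemma}

\begin{proof}
The field $u-K*(f+h)$ is harmonic in the disk, so its value at $z$ is its average there. The average of $|u-V|$ is at most $\|u-V\|_{L^2}/r$, and that of $|K*(f+h)|$ is at most $\|f+h\|_{L^1}/r$. It remains to bound $K*h$ by \eqref{BS}.
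\end{proof}

To pass to the limit we use the local, time independent form of Delort's compactness theorem \cite{Delort}, see also \cite{EM,Schochet}.

\begin{lemma}[Delort]\label{delort}
Let $O\subset\R^2$ be open, and let $u^n$ be divergence free fields converging weakly to $u$ in $L^2_{\rm loc}(O)$. Assume that $\curl u^n=f^n+h^n$, where $h^n$ is bounded in $L^p(O)$ and the $f^n$ are bounded in $L^1(O)$ and all of the same sign. Then $u_1^nu_2^n\to u_1u_2$ and $(u^n_1)^2-(u_2^n)^2\to u_1^2-u_2^2$ in the sense of distributions on $O$.
\end{lemma}

\section{Propagation of vorticity}

We first consider vorticity of one sign, moved by its own velocity and by an external field. No norm of the vorticity other than its mass enters the estimate.

\begin{lemma}\label{moments}
Let $\nu\geq0$, and let $\om\geq0$ be a bounded solution of \eqref{linear} on $[0,\tau]$, of mass at most $M$, with $u=\pm K*\om+b$. Let $f:\R^2\to[0,1]$ be smooth, equal to $0$ on $\supp\om(0)$ and to $1$ outside a compact set. Put $\Lambda=\|\nabla f\|_{L^\infty}^2+2\|D^2f\|_{L^\infty}$. If $N\geq0$ is an integer such that
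\begin{equation}\label{small}
\int_0^\tau\Big(\|b\cdot\nabla f\|_{L^\infty}+\Lambda M+\nu\Lambda N\Big)\d t\leq\frac1{72},
\end{equation}
then $\int f^N\om(\tau)\leq2^{-N}M$.
\end{lemma}

\begin{proof}
Denote the integrand in \eqref{small} by $B(t)$, and set
\[
m_n(t)=\int f^n\om(t),\qquad R(t)=\Big(18\int_0^tB\Big)^{1/2}\leq\frac12 .
\]
We prove by induction that
\begin{equation}\label{induction}
m_n(t)\leq\frac{M\,R(t)^n}{(n+1)^2},\qquad 0\leq n\leq N.
\end{equation}
Since $K$ is odd, the self-interaction can be symmetrized as in \cite{Schochet}:
\begin{multline*}
m_n'=\pm\frac12\iint K(z-z')\cdot\big(\nabla f^n(z)-\nabla f^n(z')\big)\om(z)\om(z')\d z\d z'\\
+\int\big(b\cdot\nabla f^n+\nu\Delta f^n\big)\om .
\end{multline*}
The case $n=0$ is clear. For $n=1$ we get $m_1'\leq MB$, hence $m_1\leq MR^2/18\leq MR/4$.

Let $2\leq n\leq N$. Factoring $f^{n-1}(z)-f^{n-1}(z')$ and using $f^{n-1}\leq f^{n-2}$, we find
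\[
|\nabla f^n(z)-\nabla f^n(z')|\leq n\Lambda|z-z'|\sum_{i+j=n-2}f^i(z)f^j(z'),
\]
as well as $|\Delta f^n|\leq n^2\Lambda f^{n-2}$. Therefore
\begin{equation}\label{hierarchy}
m_n'\leq\frac{n\Lambda}{4\pi}\sum_{i+j=n-2}m_im_j+n\big(\|b\cdot\nabla f\|_{L^\infty}+\nu\Lambda N\big)m_{n-2}.
\end{equation}
Now
\[
\sum_{i+j=n-2}\frac1{(i+1)^2(j+1)^2}=\frac1{n^2}\sum_{i+j=n-2}\Big(\frac1{i+1}+\frac1{j+1}\Big)^2\leq\frac7{n^2},
\]
and $(n-1)^{-2}\leq4n^{-2}$. Inserting the induction hypothesis in \eqref{hierarchy} gives
\[
m_n'\leq\frac4nMBR^{n-2}\leq\frac{9n}{(n+1)^2}MBR^{n-2}=\frac{\rm d}{{\rm d}t}\,\frac{MR^n}{(n+1)^2}.
\]
Since $m_n(0)=0$, this proves \eqref{induction}.
\end{proof}

We now apply the lemma to two vorticities of opposite signs, each of which acts as an external field on the other.

\begin{proposition}\label{propagation}
There are absolute constants $c_0,c_1>0$ with the following property. Let $S_\pm$ be compact sets at distance at least $5r$ from each other. Let $\om^\pm\geq0$ be bounded solutions of \eqref{linear} on $[0,\tau]$, of mass at most $M$, initially supported in $N_r(S_\pm)$. Assume that, for some $A\geq M$,
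\begin{equation}\label{drift}
|u-K*(\om^+-\om^-)|\leq A/r\quad\text{on }[0,\tau]\times N_{2r}(S_+\cup S_-),
\end{equation}
and that $\tau\leq c_0r^2/A$ and $0\leq\nu\leq c_1A$. Then, for $0<t\leq\tau$,
\begin{equation}\label{leak}
\int_{\R^2\setminus N_{2r}(S_\pm)}\om^\pm(t)\leq2M\,2^{-c_0r^2/(\nu t)},
\end{equation}
the right-hand side being zero if $\nu=0$. Moreover,
\begin{equation}\label{leakp}
\|\om^\pm(t)\|_{L^p(\R^2\setminus N_{2r}(S_\pm))}\leq C(p,M,r).
\end{equation}
\end{proposition}

\begin{proof}
By mollifying an indicator function we obtain $f_\pm$ with values in $[0,1]$, equal to $0$ on $N_r(S_\pm)$ and to $1$ outside $N_{2r}(S_\pm)$, such that $|\nabla f_\pm|\leq C/r$ and $\Lambda\leq C/r^2$ with $C$ absolute. Let $\om^\pm_{\rm out}$ be the restriction of $\om^\pm$ to the complement of $N_{2r}(S_\pm)$, and set
\[
e(t)=\|K*\om^+_{\rm out}(t)\|_{L^\infty}+\|K*\om^-_{\rm out}(t)\|_{L^\infty}.
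\]
This function is bounded. The sets $N_{2r}(S_\pm)$ are at distance at least $r$, so $b_\pm=u\mp K*\om^\pm$ satisfies $|b_\pm|\leq2A/r+e(t)$ on $N_{2r}(S_\pm)$.

Let $[0,\tau']$ be the largest subinterval of $[0,\tau]$ on which $\int_0^te\leq c_0r$. Fix $t\in(0,\tau']$, and take $N=\lfloor c_0r^2/(\nu t)\rfloor$, or $N$ arbitrary if $\nu=0$. The integral in \eqref{small}, taken over $[0,t]$, is at most $Cc_0$. We fix $c_0$ so that this is at most $1/72$. Lemma \ref{moments} then gives \eqref{leak} on $(0,\tau']$.

If $\nu=0$ it follows that $e=0$ there. If $\nu>0$, put $s=r^2/(\nu t)$, so that $s\geq1/(c_0c_1)$. By \eqref{nash} we have $\|\om^\pm(t)\|_{L^\infty}\leq CMs/r^2$, and by \eqref{BS}
\[
e(t)\leq\frac{CM}r\big(s\,2^{-c_0s}\big)^{1/2}\leq\frac A{2r}
\]
if $c_1$ is small enough. In both cases $\int_0^{\tau'}e\leq c_0r/2$, so $\tau'=\tau$. Finally, \eqref{leakp} follows by interpolating between \eqref{leak} and the $L^\infty$ bound.
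\end{proof}

\section{Flows in the full plane and flows with mollified initial data}

In this section we consider two approximations which have no boundary layer.
\begin{enumerate}
\item[(i)] $\Om=\R^2$, and $u^n$ is the solution of \eqref{NS} with viscosity $\nu_n\to0$.
\item[(ii)] $\Om$ is any domain as in Section 2, and $u^n$ is the smooth Euler flow with datum $u_0^n\in V+L^2_\sigma$. Here $u_0^n-u_0\to0$ in $L^2$ and $\curl u_0^n=\eta_n*\curl u_0$, with nonnegative mollifiers $\eta_n$ whose supports shrink to the origin.
\end{enumerate}
For separated data, case (ii) includes the construction in \cite[Theorem 5.3]{ILNS}.

\begin{theorem}\label{nolayer}
Let $u_0$ be separated. There exists $T>0$ such that, in both cases, every subsequence of $u^n$ has a further subsequence for which $u^n(t)\rightharpoonup u(t)$ in $V+L^2_\sigma$ for all $t\in[0,T]$. Every such limit is a boundary-coupled weak solution which remains separated and conserves the circulation around each $\Gamma_j$. If $\Om=\R^2$ and $g=0$, one can take any finite $T\leq c\,d^2/M$, where $c>0$ is an absolute constant.
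\end{theorem}

\begin{proof}
In case (i) we also mollify the datum, as explained in Section 2. Omitting the index $n$, write $\curl u^n=\om^+-\om^-+h$, where the three terms solve \eqref{linear} and their initial values are the mollifications of $\mu^+$, $\mu^-$ and $g$. Then $\|h(t)\|_{L^s}\leq\|g\|_{L^s}$ for $s=1,p$. Let $r=\min(1,d/5)$. By \eqref{energy} and Lemma \ref{remainder}, condition \eqref{drift} holds for $t\leq1$ with some $A\geq M$ independent of $n$. Hence Proposition \ref{propagation} applies for large $n$ up to the time $T=\min(1,c_0r^2/A)$. If $\Om=\R^2$ and $g=0$, the left-hand side of \eqref{drift} vanishes, and we may instead take $A=M$, any $r\leq d/5$, and $T=c_0r^2/M$.

For divergence free $\phi\in C_c^\infty(\Om)$ the functions $t\mapsto\int u^n\cdot\phi$ are uniformly Lipschitz. Such fields are dense in $L^2_\sigma$, so \eqref{energy} and the Arzel\`a--Ascoli theorem give a subsequence converging weakly for each $t$, with a weakly continuous limit $u$.

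Fix $t$. By \eqref{leakp}, Lemma \ref{delort} applies in each of the open sets $\Om\setminus N_{2r}(S_-)$ and $\Om\setminus N_{2r}(S_+)$, which cover $\Om$. Near $\partial\Om$ the vorticity is bounded in $L^p$, so $u^n(t)$ is bounded in $W^{1,p}$ there and converges uniformly. If $\phi$ is divergence free, then $u\otimes u:\nabla\phi$ involves only $u_1u_2$ and $u_1^2-u_2^2$. A partition of unity therefore gives
\begin{equation}\label{quadratic}
\int_\Om u^n(t)\otimes u^n(t):\nabla\phi\longrightarrow\int_\Om u(t)\otimes u(t):\nabla\phi
\end{equation}
for every divergence free $\phi\in C^\infty_c(\overline\Om)$. Identity \eqref{weak} follows by dominated convergence in time. The circulations of $u^n$ are constant by Kelvin's theorem, and they converge to those of $u$.

Finally, for $0<t\leq T$ let $\mu_t^\pm$ and $g_t$ be weak limit points of $\om^\pm(t)$ and $h(t)$. For large $n$, Proposition \ref{propagation} also applies on $[0,t]$ with $r$ replaced by $r'=(At/c_0)^{1/2}\leq r$. Thus the mass of $\om^\pm(t)$ outside the compact set $N_{2r'}(S_\pm)$ tends to zero. It follows that $\mu_t^\pm$ is supported in this set and has the same mass as $\mu^\pm$, so $u$ remains separated.
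\end{proof}

In particular, for compactly supported nonnegative sheets the inequality between circulations in \cite[Theorem 7.2]{ILNS} is an equality on an initial time interval.

\section{The vanishing viscosity limit with no-slip boundary}

We now come to the main result.

\begin{theorem}\label{main}
Let $\Om$ be a bounded or exterior domain with real analytic boundary, let $u_0$ be separated, and let $u^\nu$ solve \eqref{NS}. There exist $T>0$ and a neighborhood $\mathcal O$ of $\partial\Om$ in $\overline\Om$ with the following properties. Every sequence $\nu_n\to0$ has a subsequence along which $u^\nu(t)\rightharpoonup u(t)$ in $V+L^2_\sigma$ for all $t\in[0,T]$. For every such limit:
\begin{enumerate}
\item[(a)] $u$ is a boundary-coupled weak solution of the Euler equations which remains separated.
\item[(b)] $\curl u(t)=0$ in $\mathcal O$, and the circulation of $u(t)$ around each $\Gamma_j$ equals that of $u_0$.
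\item[(c)] $u^\nu(t)\to u(t)$ strongly in $L^2(\mathcal O)$ for each $t\in[0,T]$.
\end{enumerate}
Moreover, for small $\nu$ the vorticity $\curl u^\nu$ is bounded in $L^2(0,T;L^1_{\rm loc}(\overline\Om))$, and
\begin{equation}\label{dissipation}
\nu\int_0^T\!\!\int_{\mathcal O}|\nabla u^\nu|^2\leq C\sqrt\nu .
\end{equation}
\end{theorem}

From now on $T\leq1$, constants $C$ are independent of $\nu$ and $T$, and we write $u$, $\om$ for $u^\nu$, $\curl u^\nu$ until we pass to the limit. We first choose $T$ small and then take $\nu$ small. We set $r=\min(1,d/5)$, and we fix $\theta\in C_c^\infty([0,1))$ equal to $1$ near $0$.

We begin by introducing coordinates near each boundary component. Parametrize it by arclength $x$, with $\Om$ on the left. The parametrization extends to a conformal map $\Phi(x+iy)$, periodic in $x$, which takes $\{0<y\leq\delta_0\}$ onto a collar in $\Om$. Let $J=|\Phi'|^2$. This function is real analytic and equals $1$ at $y=0$. We write $f_k(y)$ for the Fourier coefficient of $f$ at the frequency $k\in(2\pi/|\Gamma_j|)\mathbb Z$, and we set $\jp k=1+|k|$. The multiplier with symbol $|k|$ is denoted by $|D|$. After decreasing $\delta_0$ we have $\|(J^{-1})_k\|_{C^1[0,\delta_0]}\leq Ce^{-\delta_0|k|}$. We can thus fix $\delta\leq\min(\delta_0,1)/10$ such that
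\begin{equation}\label{flat}
\sum_k\jp ke^{\delta\jp k}\sup_{0\leq y\leq7\delta}|(J^{-1}-1)_k(y)|\leq\frac14 .
\end{equation}
We also require that the collars $\{y\leq10\delta\}$ be disjoint from each other, from $N_{4r}(S_\pm)$, and from the supports of $g$ and $V$.

In a collar, let $\psi$ be the stream function of $u$ which vanishes on the boundary, viewed as a function of $(x,y)$, and let $v=(-\partial_y\psi,\partial_x\psi)$. Then $|v|=J^{1/2}|u|$ and, with derivatives taken in $(x,y)$,
\begin{equation}\label{vort}
J\partial_t\om+v\cdot\nabla\om=\nu\Delta\om,\qquad\Delta\psi=J\om .
\end{equation}
Let $\chi(y)$ be a smooth cutoff, equal to $1$ for $y\leq6\delta$ and supported in $\{y<7\delta\}$. Let $\zeta$ be equal to $1-\chi$ in the collars, to $1$ in the rest of $\Om$, and to $0$ outside $\Om$.

Next we isolate the part of the velocity induced by the vorticity near the wall. On functions vanishing for large $y$, the operator $|D|-\partial_y$ has the inverse
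\[
(\cI f)_k(y)=\int_y^\infty e^{-|k|(y'-y)}f_k(y')\d y'.
\]
We define
\[
q=\cI(\chi J\om),\qquad\psi^B_k(y)=-\int_0^ye^{-|k|(y-y')}q_k(y')\d y',\qquad\psi^E=\psi-\psi^B,
\]
and we let $v=v^B+v^E$ be the corresponding splitting of the velocity. Since $(|D|+\partial_y)\psi^B=-q$, we have $\Delta\psi^B=\chi J\om$. Hence
\begin{equation}\label{outer}
\Delta\psi^E=J\zeta\om\quad\text{for }0<y<10\delta,\qquad\psi^E|_{y=0}=0 .
\end{equation}
Moreover,
\begin{equation}\label{vB}
v^B_{1,k}=q_k+|k|\psi_k^B,\qquad v^B_{2,k}=ik\psi_k^B,\qquad\partial_yv^B_{1,k}=\partial_yq_k-|k|v_{1,k}^B,
\end{equation}
and Young's inequality gives
\begin{equation}\label{vBbound}
\|v_k^B\|_{L^s_y}\leq3\|q_k\|_{L^s_y}\quad(1\leq s\leq\infty),\qquad\|v_{2,k}^B\|_{L^\infty_y}\leq|k|\,\|q_k\|_{L^1_y}.
\end{equation}

As explained in Section 2, it suffices to prove the theorem for slightly modified data. We mollify $\curl u_0$. In each collar we also replace the initial stream function $\psi_0$, which is harmonic and smooth up to the boundary, by $(1-\theta(y/\ell_0))\psi_0$ with $\ell_0<\delta$. The new datum lies in $V+(H^2\cap H_0^1)$, and $q(0)=(|D|+\partial_y)(\theta(y/\ell_0)\psi_0)$. The $L^2$ norm of this second modification of the velocity and the $H^1_xL^2_y$ norm of $q(0)$ are both $O(\ell_0^{1/2})$. We may therefore assume that
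\begin{equation}\label{q0}
\|q(0)\|_{H^1_xL^2_y}\leq e^{-1/\nu}.
\end{equation}

The proof is a continuity argument. Let $\beta(t)$ be the maximum of $|v(t)|$ over the regions $\{y\leq9\delta\}$ of all the collars. It is continuous in $t$. Let $\tau\in(0,T]$ be the largest time such that
\begin{equation}\label{bootstrap}
\int_0^\tau\beta^2\d t\leq1 .
\end{equation}
We first show that up to this time the strip $\Sigma=\{2\delta<y<8\delta\}$ contains almost no vorticity.

\begin{lemma}\label{gap}
If $T$ and $\nu$ are small enough, then
\[
\|\om\|_{L^\infty(0,\tau;L^2(\Sigma))}+\|\om\|_{L^2(0,\tau;H^1(\Sigma))}\leq e^{-1/(2\nu)}.
\]
\end{lemma}

\begin{proof}
Take $\eta,\varphi\in C_c^\infty((\delta,9\delta);[0,1])$, functions of $y$, with $\varphi=1$ on $[2\delta,8\delta]$ and $\eta=1$ on $\supp\varphi$. Let $E=\int J\eta^2e^{2\varphi/\nu}\om^2$, so that $E(0)=0$. By \eqref{vort},
\[
\frac{E'}2+\nu\int\eta^2e^{2\varphi/\nu}|\nabla\om|^2=\int\Big(\eta\eta'+\frac{\eta^2\varphi'}\nu\Big)e^{2\varphi/\nu}\big(v_2\om^2-2\nu\om\,\partial_y\om\big).
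\]
Since $\varphi=0$ wherever $\eta'\neq0$, Young's inequality yields
\[
E'+\nu\int\eta^2e^{2\varphi/\nu}|\nabla\om|^2\leq C\Big(\frac{1+\beta}\nu+\beta^2\Big)E+C\|\nabla u\|_{L^2(\Om)}^2 .
\]
By \eqref{bootstrap} we have $\int_0^\tau(1+\beta)\leq2\sqrt T$. Gronwall's lemma and \eqref{energy} now give
\[
\sup_{[0,\tau]}E+\nu\int_0^\tau\!\!\int\eta^2e^{2\varphi/\nu}|\nabla\om|^2\leq C\nu^{-1}e^{C\sqrt T/\nu}.
\]
On $\Sigma$ the weight equals $e^{2/\nu}$, so it suffices to take $C\sqrt T\leq1/2$ and $\nu$ small.
\end{proof}

The following proposition will be proved in the next section.

\begin{proposition}\label{layer}
If $T$ is small enough then, for all sufficiently small $\nu$,
\begin{gather*}
\sup_{[0,\tau]}\|v^B\|_{L^2}\leq C\nu^{1/4},\\
\int_0^\tau\Big(\|v^B\|_{L^\infty}^2+\|\chi\om\|_{L^1}^2+\sqrt\nu\,\|\nabla v^B\|_{L^2}^2\Big)\d t\leq CT^{1/4}.
\end{gather*}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
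We first estimate the interior vorticity on $[0,\tau]$. In the whole plane,
\[
(\partial_t+u\cdot\nabla-\nu\Delta)(\zeta\om)=\om\,u\cdot\nabla\zeta-2\nu\nabla\zeta\cdot\nabla\om-\nu\om\Delta\zeta .
\]
The right-hand side is supported in the strips $\Sigma$. By \eqref{bootstrap} and Lemma \ref{gap}, its norm in $L^2(0,\tau;L^1\cap L^2)$ is at most $Ce^{-1/(2\nu)}$. Let $\om^\pm$ solve \eqref{linear} with the mollifications of $\mu^\pm$ as data, and define $h$ by
\[
\zeta\om=\om^+-\om^-+h .
\]
The initial value of $h$ is the mollification of $g$. We apply Duhamel's formula and \eqref{nash}, noting that $t^{1/p-1/2}$ is square integrable near $0$. This gives
\[
\sup_{[0,\tau]}\|h\|_{L^s}\leq\|g\|_{L^s}+C\nu^{-1/2}e^{-1/(2\nu)},\qquad s=1,p.
\]
Since $\zeta=1$ on $N_{3r}(S_\pm)$, Lemma \ref{remainder} shows that \eqref{drift} holds with some $A\geq M$ independent of $\nu$ and $T$. We require $T\leq c_0r^2/A$. Then \eqref{leak} and \eqref{leakp} hold on $[0,\tau]$, and in particular $\zeta\om$ is bounded in $L^p$ on the collars.

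By \eqref{energy} and Proposition \ref{layer}, $v^E$ is bounded in $L^2$. Elliptic regularity for \eqref{outer} therefore gives
\begin{equation}\label{vE}
\sup_{[0,\tau]}\|v^E\|_{W^{1,p}(\{y<9\delta\})}\leq C .
\end{equation}
Since $p>2$, this and Proposition \ref{layer} imply $\int_0^\tau\beta^2\leq CT^{1/4}$. We fix $T$ so that the right-hand side is at most $1/2$. By the definition of $\tau$ we must then have $\tau=T$, and all the estimates hold on $[0,T]$. Let $\mathcal O$ be the union of the collars $\{y<4\delta\}$. The $L^1$ bound for the vorticity and \eqref{dissipation} follow from the splitting of $\zeta\om$, Proposition \ref{layer} and \eqref{vE}.

We now restore the index $\nu$, and extract a subsequence with limit $u$ as in the proof of Theorem \ref{nolayer}. Fix $t$. Since $v^B(t)\to0$ in $L^2$ and \eqref{vE} holds, $u^\nu(t)$ converges strongly in $L^2(\{y<9\delta\})$. This proves (c). In the interior of $\{\zeta=1\}$ we apply Lemma \ref{delort} away from $N_{2r}(S_-)$ and away from $N_{2r}(S_+)$. Hence \eqref{quadratic} holds again for all divergence free $\phi\in C_c^\infty(\overline\Om)$, and we obtain \eqref{weak} for test fields vanishing near $\partial\Om$.

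By \eqref{outer} and Lemma \ref{gap}, $\curl u(t)=0$ in $\{y<8\delta\}$. Thus $\curl u(t)$ is the limit of $\om^+-\om^-+h$, and the last paragraph of the proof of Theorem \ref{nolayer} gives the required decomposition of the vorticity. It also follows that $u(t)$ is smooth on $\{0\leq y\leq7\delta\}$, uniformly in $t$, and that $u\cdot\nabla u=\nabla|u|^2/2$ there.

Let $\phi$ be a test field tangent to the boundary. In each collar $\phi=\nabla^\perp\xi$ with $\xi=0$ on the boundary. Put $\phi^\ell=\nabla^\perp(\theta(y/\ell)\xi)$, the gradients being taken in the original variables. Identity \eqref{weak} holds for $\phi-\phi^\ell$. The fields $\phi^\ell$ and $\partial_t\phi^\ell$ are uniformly bounded and supported in a set of area $O(\ell)$, and
\[
\int_\Om u\otimes u:\nabla\phi^\ell=-\frac12\int_\Om\nabla|u|^2\cdot\phi^\ell=0 .
\]
Letting $\ell\to0$ proves (a). Finally, take $\phi=\nabla^\perp\chi$ in the collar of $\Gamma_j$ and $\phi=0$ elsewhere. The quadratic term vanishes for the same reason, so $\int u(t)\cdot\phi$ is constant. Up to its sign, this integral is the circulation around $\Gamma_j$. This proves (b).
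\end{proof}

\section{Estimates in the boundary layer}

This section is devoted to the proof of Proposition \ref{layer}. We work in one collar, on the interval $[0,\tau]$. Besides the equations, we use only \eqref{energy}, \eqref{q0} and Lemma \ref{gap}.

We start with two consequences of the energy bound. Set
\[
\varpi_k=-(|k|+\partial_y)\psi_k=v_{1,k}+i\sgn(k)\,v_{2,k}.
\]
Then $(|D|-\partial_y)\varpi=J\om$, and consequently
\begin{equation}\label{qformula}
q=\chi\varpi+\cI(\chi'\varpi).
\end{equation}
It follows that $q$, $v^B$ and $v^E$ are bounded in $L^2$. By \eqref{outer}, for $y<6\delta$ the function $\psi_k^E$ is a multiple of $\sinh(|k|y)$, or of $y$ if $k=0$. Hence
\begin{equation}\label{analytic}
\|v_k^E\|_{C^1[0,4\delta]}\leq Ce^{-\delta|k|},\qquad v^E_{2,k}(0)=0 .
\end{equation}
Next, the no-slip condition gives $\varpi_k(0)=0$. By \eqref{qformula}, the boundary value of $q_k$ is
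\begin{equation}\label{trace}
U_k(t):=q_k(t,0)=\int_{6\delta}^{7\delta}e^{-|k|y}\chi'\varpi_k\d y=\int_\Om(u-V)\cdot Z_k .
\end{equation}
Here $Z_k$ is a smooth, time independent, complex vector field supported in $\{6\delta\leq y\leq7\delta\}$, and $\|Z_k\|_{H^4}\leq Ce^{-\delta|k|}$.

We now derive the equation for $q$. Let $\kappa(y)$ be a smooth cutoff, equal to $1$ for $y\leq3\delta$ and supported in $\{y<4\delta\}$. Multiplying \eqref{vort} by $\chi$ we find
\begin{gather*}
\partial_t(\chi J\om)-\nu\Delta(\chi\om)+\dive(\kappa\chi\om v)=F_0,\\
F_0=\chi'v_2\om-2\nu\chi'\partial_y\om-\nu\chi''\om-\dive\big((1-\kappa)\chi\om v\big).
\end{gather*}
We apply $\cI$, use $\cI\Delta=-(|D|+\partial_y)$, and pass to the variables
\[
\ep=\sqrt\nu,\qquad Y=y/\ep,\qquad Q(t,x,Y)=q(t,x,\ep Y).
\]
Let $P=\ep|D|-\partial_Y$, so that $PQ=\ep\chi J\om$, and let $\cT=\ep^{-1}\cI$ be the inverse of $P$. The result is
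\begin{equation}\label{Qeq}
\partial_tQ+(\ep|D|+\partial_Y)(J^{-1}PQ)+\cT\partial_x(a\,PQ)+\cT\partial_Y(b\,PQ)=F,
\end{equation}
where
\[
a=\frac{\kappa v_1}J,\qquad b=\frac{\kappa v_2}{\ep J},\qquad F=\cI F_0 .
\]

Our norms are analytic in $x$ up to the frequency $1/\nu$, and have a Gaussian weight in $Y$. Let
\[
m(k)=1+\min(|k|,1/\nu),\qquad \delta/4\leq\rho\leq\delta/2 .
\]
The function $m$ is subadditive. For $f$ supported in $\{Y\leq7\delta/\ep\}$ we define
\begin{gather*}
|f_k|_\rho=\|e^{\rho Y^2}f_k\|_{L^2(0,\infty)},\qquad[f]_k=e^{\rho m(k)}|f_k|_\rho,\qquad\|f\|^2=\sum_k\jp k^2[f]_k^2,\\
\cN(f)^2=\sum_k\jp k^3[f]_k^2,\qquad\cD(f)^2=\|\partial_Yf\|^2+\|\ep\partial_xf\|^2 .
\end{gather*}
The real inner product associated with $\|\cdot\|$ is denoted by $(\cdot,\cdot)$. An integration by parts gives $|f_k'|_\rho^2\geq2\rho|f_k|_\rho^2$, with no condition at $Y=0$.

Since $\delta\leq1/10$, the weight $e^{\rho(m(k)+Y^2)}$ is at most $e^{1/(8\nu)}$ for $Y\leq7\delta/\ep$. This makes $F$ negligible. Indeed, $F_0$ is supported in $\{3\delta\leq y\leq7\delta\}$, and on this set interior elliptic regularity bounds $v$ in $H^2$ by $C(1+\|\om\|_{H^1(\Sigma)})$. Hence
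\[
\|F\|_{H^1_xL^2_y}\leq C\|F_0\|_{L^2}\leq C\big(1+\|\om\|_{H^1(\Sigma)}\big)\|\om\|_{H^1(\Sigma)} .
\]
From Lemma \ref{gap} and \eqref{q0} we obtain, for small $\nu$,
\begin{equation}\label{Fsmall}
\|Q(0)\|+\int_0^\tau\|F\|\d t\leq C\nu^{-1/4}e^{-3/(8\nu)}\leq T .
\end{equation}

The next lemma removes the boundary value of $Q$. Some care is needed, because the time derivative of $U_k$ involves the stress on the wall, which the energy does not control.

\begin{lemma}\label{lift}
There is a function $\tU(t,x,Y)$, supported in $\{Y\leq1\}$, such that $\tU_k(t,0)=U_k(t)$ and, for $\rho=\delta/2$,
\[
\sup_{[0,\tau]}\cN(\tU)^2+\int_0^\tau\cD(\tU)^2\d t+\Big(\int_0^\tau\|\partial_t\tU\|\d t\Big)^2\leq CT^{1/4}.
\]
\end{lemma}

\begin{proof}
In \eqref{trace} we may replace $Z_k$ by its Leray projection $\mathbb PZ_k$, which obeys the same $H^4$ bound. In every collar write $\mathbb PZ_k=\nabla^\perp\xi_k$, with $\xi_k=0$ on the boundary. For $0<\ell<\delta$ let $C_k^\ell$ be equal to $\nabla^\perp(\theta(y/\ell)\xi_k)$ in the collars and to zero elsewhere. This field is supported in $\{y\leq\ell\}$, and
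\[
|C_k^\ell|+\ell|\nabla C_k^\ell|+\ell|\partial_\ell C_k^\ell|\leq Ce^{-\delta|k|}.
\]
The field $Z_k^\ell=\mathbb PZ_k-C_k^\ell$ is divergence free and vanishes near $\partial\Om$. Set $U_k^\ell=\int(u-V)\cdot Z_k^\ell$. Then $|U_k^\ell|\leq Ce^{-\delta|k|}$, and $U_k^\ell\to U_k$ as $\ell\to0$. By \eqref{NS},
\[
\partial_tU_k^\ell=\int_\Om(u\otimes u-\nu\nabla u):\nabla Z_k^\ell .
\]
Using \eqref{energy} and the Poincar\'e inequality $\|u\|_{L^2(\{y<\ell\})}\leq C\ell\|\nabla u\|_{L^2}$, we get
\begin{align*}
|\partial_\ell U_k^\ell|&\leq Ce^{-\delta|k|}\,\ell^{1/2}\|\nabla u\|_{L^2},\\
|\partial_tU_k^\ell|&\leq Ce^{-\delta|k|}\big(1+\ell\|\nabla u\|_{L^2}^2+\nu\ell^{-1/2}\|\nabla u\|_{L^2}\big).
\end{align*}

We now let the width of the corrector depend on $Y$. With $\sigma=\sqrt T$, define
\[
\tU_k(t,Y)=\theta(Y/\sigma)\,U_k^{\ell(Y)}(t),\qquad\ell(Y)=\nu\sqrt Y .
\]
Let $G=\sqrt\nu\,\|\nabla u\|_{L^2}$, so that $\int_0^1G^2\leq C$. For $0<Y\leq\sigma$ the bounds above give
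\begin{align*}
|\partial_Y\tU_k|&\leq Ce^{-\delta|k|}\big(\sigma^{-1}+Y^{-1/4}G\big),\\
|\partial_t\tU_k|&\leq Ce^{-\delta|k|}\,Y^{-1/4}(1+G^2).
\end{align*}
On this range the weight is at most $Ce^{\delta|k|/2}$. Therefore
\[
\cN(\tU)^2\leq C\sigma,\quad\cD(\tU)^2\leq C(\sigma^{-1}+\sigma^{1/2}G^2),\quad\|\partial_t\tU\|\leq C\sigma^{1/4}(1+G^2),
\]
and it remains to integrate in time.
\end{proof}

We turn to the transport terms. The point of the following estimate is that they lose only one derivative in $x$ and one in $Y$.

\begin{lemma}\label{nonlinear}
For every $w$ supported in $\{Y\leq7\delta/\ep\}$,
\begin{multline*}
\big|\big(\cT\partial_x(a\,PQ)+\cT\partial_Y(b\,PQ),w\big)\big|\\
\leq C\big(1+\cD(Q)\big)\cN(Q)\cN(w)+C\cD(Q)\|(1+Y)w\| .
\end{multline*}
\end{lemma}

\begin{proof}
Let $\cT_k$ be the action of $\cT$ at the frequency $k$. Since $Y'^2-Y^2\geq(Y'-Y)^2$ for $Y'\geq Y\geq0$,
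\[
e^{\rho Y^2}|\cT_kf(Y)|\leq\int_Y^\infty e^{-\ep|k|(Y'-Y)-\rho(Y'-Y)^2}e^{\rho Y'^2}|f(Y')|\d Y'.
\]
We also have $\cT_k\partial_Y=\ep|k|\cT_k-1$ and $1+Y'\leq(1+Y)(1+Y'-Y)$. Young's inequality thus gives, uniformly in $k$ and $\ep$,
\begin{gather}
|\cT_kf|_\rho\leq C\min\big(|f|_\rho,\|e^{\rho Y^2}f\|_{L^1}\big),\label{T1}\\
|(1+Y)^{-s}\cT_k\partial_Yf|_\rho\leq C|(1+Y)^{-s}f|_\rho,\qquad s=0,1.\label{T2}
\end{gather}

Put $\alpha_k=[Q]_k$ and $\gamma_k=[\partial_YQ]_k+\ep|k|[Q]_k$. Then $[PQ]_k\leq\gamma_k$ and $\alpha_k\leq C\gamma_k$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{sums}
\begin{split}
\|\gamma\|_{\ell^1}+\|\jp k\gamma\|_{\ell^2}&\leq C\cD(Q),\\
\|\jp k^{1/2}\alpha\|_{\ell^1}+\|\jp k^{3/2}\alpha\|_{\ell^2}&\leq C\cN(Q).
\end{split}
\end{equation}
Let $\alpha^*$ and $\gamma^*$ be the convolutions of these sequences with $e^{-\delta|k|/4}$. They also satisfy \eqref{sums}.

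Split $a=a^B+a^E$ and $b=b^B+b^E$ according to $v=v^B+v^E$. We use \eqref{vB}, \eqref{vBbound}, \eqref{analytic} and the decay of $(\kappa/J)_k$, together with $\|Q_k\|_{L^1}\leq C|Q_k|_\rho$ and $\|Q_k\|_{L^\infty}\leq C|\partial_YQ_k|_\rho$. With all norms taken in $Y$, this gives
\begin{align*}
e^{\rho m(l)}\big(\|a_l^B\|_{L^2}+\jp l^{-1}\|b^B_l\|_{L^\infty}\big)&\leq C\alpha_l^*,\\
e^{\rho m(l)}\big(\|a_l^B\|_{L^\infty}+\|\partial_Ya_l^B\|_{L^2}+\ep|l|\,\|a_l^B\|_{L^2}\big)&\leq C\gamma_l^*,\\
e^{\rho m(l)}\big(\jp l\|a_l^E\|_{W^{1,\infty}}+\|b_l^E/Y\|_{L^\infty}\big)&\leq Ce^{-\delta|l|/4}.
\end{align*}
The factor $1/\ep$ in $b$ has been cancelled by $\|q_l\|_{L^1_y}=\ep\|Q_l\|_{L^1_Y}$ in the first line, and by $v_2^E|_{y=0}=0$ in the third. In what follows $k=l+j$, so that $m(k)\leq m(l)+m(j)$.

Consider first the term containing $a$. A direct computation gives
\begin{equation}\label{parts}
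\cT_k\big(a_l(PQ)_j\big)=a_lQ_j+\cT_k\Big(\big(\partial_Ya_l+\ep(|j|-|k|)a_l\big)Q_j\Big).
\end{equation}
We can estimate either side of \eqref{parts} by means of \eqref{T1}. Doing both for $a^B$, and using the right-hand side for $a^E$, we obtain
\begin{align*}
e^{\rho m(k)}\big|\cT_k\big(a_l^B(PQ)_j\big)\big|_\rho&\leq C\min\big(\alpha_l^*\gamma_j,\gamma_l^*\alpha_j\big),\\
e^{\rho m(k)}\big|\cT_k\big(a_l^E(PQ)_j\big)\big|_\rho&\leq Ce^{-\delta|l|/4}\alpha_j .
\end{align*}
We take the first entry of the minimum if $|l|\geq|j|$, and the second otherwise. Then $|(\cT\partial_x(a\,PQ),w)|$ is at most
\[
C\sum_{l,j}\jp k^{3/2}[w]_k\Big(\jp l^{3/2}\alpha_l^*\gamma_j+\big(\gamma_l^*+\jp l^{3/2}e^{-\delta|l|/4}\big)\jp j^{3/2}\alpha_j\Big).
\]
By Young's inequality and \eqref{sums}, this is at most $C(1+\cD(Q))\cN(Q)\cN(w)$.

For $b^B$ we use \eqref{T2} with $s=0$, and the inequality $\jp k^{1/2}\jp l\leq2\jp l^{3/2}+\jp l^{1/2}\jp j$. We get
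\begin{align*}
|(\cT\partial_Y(b^BPQ),w)|&\leq C\sum_{l,j}\jp k^{3/2}[w]_k\big(\jp l^{3/2}+\jp l^{1/2}\jp j\big)\alpha_l^*\gamma_j\\
&\leq C\cD(Q)\cN(Q)\cN(w).
\end{align*}
For $b^E$ we use \eqref{T2} with $s=1$, which gives
\begin{align*}
|(\cT\partial_Y(b^EPQ),w)|&\leq C\sum_{l,j}\jp k^2[(1+Y)w]_k\,e^{-\delta|l|/4}\gamma_j\\
&\leq C\cD(Q)\|(1+Y)w\|.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Proposition \ref{layer}]
Let $w=Q-\tU$, which vanishes at $Y=0$. We let $\rho$ depend on time according to
\[
\rho'=-\lambda\Theta,\qquad\rho(0)=\delta/2,\qquad\Theta=1+\cD(w)^2+\cD(\tU)^2,
\]
where $\lambda$ is a large constant to be chosen. For fixed $\nu$ the exponent $m(k)+Y^2$ is bounded, and $u-V$ is continuous in $H^2$. Hence $\Theta$ is continuous in $t$ and smooth in $\rho$, and this differential equation has a solution. We work on the largest subinterval $[0,\tau']$ of $[0,\tau]$ on which $\rho\geq\delta/4$. The norms increase with $\rho$, so \eqref{Fsmall} and Lemma \ref{lift} remain valid there.

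We take the inner product of \eqref{Qeq} with $w$. After an integration by parts the viscous term becomes
\[
\big(J^{-1}(Pw+P\tU),\,Pw-4\rho Yw\big).
\]
By \eqref{flat}, multiplication by $J^{-1}-1$ has norm at most $1/4$. Moreover
\[
\|Pw\|^2=\cD(w)^2+4\rho\,(Y\ep|D|w,w)\geq\cD(w)^2 .
\]
The viscous term is therefore at least $\frac12\cD(w)^2-C\|Yw\|^2-C\cD(\tU)^2$. In Lemma \ref{nonlinear} we have $1+\cD(Q)\leq C\Theta^{1/2}$ and $\cN(Q)\leq\cN(w)+C$. Thus
\begin{multline}\label{basic}
\frac12\frac{\rm d}{{\rm d}t}\|w\|^2+\lambda\Theta\big(\|m(D)^{1/2}w\|^2+\|Yw\|^2\big)+\frac12\cD(w)^2\\
\leq C\Theta^{1/2}\cN(w)^2+C\Theta^{1/2}\big(1+\|(1+Y)w\|\big)\\
+C\|Yw\|^2+C\cD(\tU)^2+\big(\|\partial_t\tU\|+\|F\|\big)\|w\| .
\end{multline}
For every frequency $k$,
\[
C\Theta^{1/2}\jp k\leq\tfrac18\nu k^2+C'\Theta\,m(k).
\]
This is clear if $|k|\leq1/\nu$, and it follows from Young's inequality if $|k|>1/\nu$. Hence the first term on the right of \eqref{basic} is at most $\frac18\cD(w)^2+C'\Theta\|m(D)^{1/2}w\|^2$. The second term is at most $\frac18\Theta+C+C\|(1+Y)w\|^2$. Since $m\geq1$ and $\Theta\geq1$, we can fix $\lambda$, independently of $\nu$ and $T$, so that
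\[
\frac{\rm d}{{\rm d}t}\|w\|^2+\frac12\cD(w)^2\leq C\big(1+\cD(\tU)^2\big)+2\big(\|\partial_t\tU\|+\|F\|\big)\|w\| .
\]
Integrating, and using \eqref{Fsmall} and Lemma \ref{lift}, we obtain
\[
\sup_{[0,\tau']}\|w\|^2+\int_0^{\tau'}\Theta\d t\leq CT^{1/4}.
\]
If $T$ is so small that $\lambda CT^{1/4}\leq\delta/8$, then $\rho\geq3\delta/8$ on $[0,\tau']$. Hence $\tau'=\tau$, and
\[
\sup_{[0,\tau]}\|Q\|^2+\int_0^\tau\cD(Q)^2\d t\leq CT^{1/4}.
\]
We return to the variable $y$. By \eqref{vB}, \eqref{vBbound} and the identity $PQ=\ep\chi J\om$,
\[
\|v^B\|_{L^2}^2\leq C\ep\|Q\|^2,\qquad\|v^B\|_{L^\infty}^2+\|\chi\om\|_{L^1}^2+\ep\|\nabla v^B\|_{L^2}^2\leq C\cD(Q)^2 .
\]
This completes the proof of the proposition, and with it that of Theorem \ref{main}.
\end{proof}

\section{Forces on the boundary components}

Let $\Psi\in C_c^\infty(\overline\Om)$ be a divergence free field which coincides with an infinitesimal rigid motion near $\Gamma_j$ and vanishes near the other components. For a boundary-coupled weak solution, the corresponding component of the force or torque on $\Gamma_j$ is defined in \cite[Section 8]{ILNS} as the distribution in time
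\begin{equation}\label{force}
-\frac{\rm d}{{\rm d}t}\int_\Om u\cdot\Psi+\int_\Om u\otimes u:\nabla\Psi .
\end{equation}
We can now show that this is the quantity selected by viscosity. Let $\hat n$ be the exterior unit normal to $\Om$, and let $\mathbb Du$ be the symmetric part of $\nabla u$.

\begin{corollary}
Along any convergent subsequence in Theorem \ref{main}, the viscous force or torque
\[
\int_{\Gamma_j}\big(\pi^\nu\hat n-2\nu(\mathbb Du^\nu)\hat n\big)\cdot\Psi\d S
\]
converges to \eqref{force} in the sense of distributions on $(0,T)$.
\end{corollary}

\begin{proof}
Multiplying \eqref{NS} by $\Psi$, we see that the boundary integral equals
\[
-\frac{\rm d}{{\rm d}t}\int_\Om u^\nu\cdot\Psi+\int_\Om u^\nu\otimes u^\nu:\nabla\Psi-2\nu\int_\Om\mathbb Du^\nu:\nabla\Psi .
\]
The first term converges by weak convergence and the second by \eqref{quadratic}. The third tends to zero by \eqref{energy}.
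\end{proof}

\section{Final remarks and open problems}

The time $T$ in Theorem \ref{main} depends only on $\Om$, $V$ and $p$, on lower bounds for $d$ and for the distance from $\supp g$ to $\partial\Om$, and on upper bounds for $M$, $\|g\|_{L^1\cap L^p}$ and $\|u_0-V\|_{L^2}$. In particular it is not limited by the Kelvin--Helmholtz instability or by the roll-up of the sheet. For example, let $\Om$ be bounded and let $\curl u_0\geq0$ be supported in a fixed compact set. Rescaling time, velocity and viscosity shows that one can take $T=c/(M+\|u_0\|_{L^2})$. For a uniform sheet of unit mass on a segment of small length $\ell$ this is of order $|\log\ell|^{-1/2}$, whereas the turnover time of the sheet is of order $\ell^2$.

It was suggested in \cite[Section 9]{ILNS} that vanishing viscosity limits should exchange vorticity with the boundary and might fail to be boundary-coupled. For separated data and analytic walls, Theorem \ref{main} shows that neither can happen before a positive waiting time. Our method says nothing about later times, when the boundary layer may detach. Likewise, Theorem \ref{nolayer} does not decide whether a limit of smooth Euler flows can lose vorticity to the wall once its support has reached it.

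Analyticity of the boundary is used only for the viscous layer, and we do not know how to dispense with it. The condition $p>2$ ensures that $g$ induces a bounded velocity, so the argument does not cover the sign-changing $L^1$ perturbations allowed in Delort's class. Finally, near the sheets we obtain only weak convergence. We do not prove that the limit is unique or that it conserves energy.

\end{document}
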